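\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\airr}{a.irr}
\DeclareMathOperator{\npar}{par}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Points of degree less than the genus on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

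\begin{document}

\begin{abstract}
We bound the number of parameters on which the degree $d$ points of a Shimura curve of genus $g$ can depend. For every congruence modular or Shimura curve, over any number field, this number is bounded in terms of $w$ alone when $d\le w(g-1)$ and $w<25/64$. Selberg's eigenvalue conjecture would replace $25/64$ by $1/2$, which is best possible. For $X_0^D(N)$ with $D>1$ the number is $O_\eps(g^{d/g+\eps})$ for all $d\le g$, so families of dimension proportional to $g$ first appear in degree $(1+o(1))g$. As an application, for odd $N$ the least degree in which $X_1(N)$ has infinitely many points equals its gonality over $\Q$, unless $J_1(N)$ has a factor of positive rank whose dimension is below an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Points of small degree on modular and Shimura curves record the isogenies and torsion that elliptic curves and abelian surfaces with quaternionic multiplication can acquire over number fields. A basic problem is to describe the infinite families of such points. In degree $2$ this was done by Bars \cite{Bars99} for $X_0(N)$, by Rotger \cite{Rotger02} for $X_0^D(1)$, and by Padurariu--Saia \cite{PS24} for $X_0^D(N)$. Here we allow the degree to be as large as the genus, and we measure the families as follows.

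\begin{definition}
Let $X$ be a curve over a number field $F$, with symmetric powers $X^{(d)}$. The \textbf{number of parameters in degree $d$}, written $\npar_F(X,d)$, is the dimension of the Zariski closure of $X^{(d)}(F)$ in $X^{(d)}$. We set it equal to $0$ if $X^{(d)}(F)$ is empty.
\end{definition}

Each closed point of degree $d$ is an element of $X^{(d)}(F)$. The least $d$ with $\npar_F(X,d)>0$ is the arithmetic degree of irrationality $\airr_F(X)$ studied in \cite{PS24}.

\begin{definition}
A \textbf{congruence curve} is a smooth projective curve $X$ over a subfield of $\C$ such that $X(\C)$ is the compactification of $\Gamma\backslash\HH$. Here $\Gamma\subset\mathrm{PSL}_2(\R)$ is a discrete group containing a principal congruence subgroup attached to a quaternion algebra over a totally real field, split at exactly one real place. We put
\[
V=V(X)=\area(\Gamma\backslash\HH)/4\pi .
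\]
\end{definition}

The curves $X_0^D(N)$ and $X_1^D(N)$ with $D\ge1$ are congruence curves, as are their Atkin--Lehner quotients. By the Gauss--Bonnet formula, the genus $g$ satisfies $g-1\le V$.

Let $W_d\subset\operatorname{Pic}^d(X)$ be the image of $X^{(d)}$. By Faltings' theorem \cite{Fal94}, parameters come from two sources: linear series of degree $d$, and translates of abelian varieties in $W_d$. Abramovich's gonality bound \cite{Abr96}, with the spectral gap of \cite{KS03,BB11} and Frey's inequality \cite{Frey94}, excludes both when $d<0.0595V$. An eigenvalue inequality of Bourguignon--Li--Yau \cite{BLY94} bounds the dimension of linear series of degree up to $0.238V$. Abramovich--Harris \cite{AH91} showed that an abelian variety of dimension $a$ in $W_d$ yields a linear series of dimension at least $a$ and degree $2d$. Together, these two results bound the number of parameters for $d\le0.119V$. For arbitrary $d<g$ there is the theorem of Debarre--Fahlaoui \cite{DF93}, which gives $a\le d/2$.

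Our first result is the following.

\begin{theorem}\label{thm:bounded}
For every $w<25/64$ there is an explicit constant $C(w)$ such that, for every congruence curve $X$ over a number field $F$,
\[
\npar_F(X,d)\le C(w)\qquad\text{whenever } d\le wV .
\]
For curves satisfying Selberg's conjecture $\lambda_1\ge1/4$, the same holds for every $w<1/2$.
\end{theorem}

The statement is false for $w=1/2$ (Proposition \ref{prop:theta}). On the Shimura curves $X_0^D(N)$ we obtain a bound that remains valid all the way to the genus.

\begin{theorem}\label{thm:power}
Let $D>1$ be an indefinite rational quaternion discriminant, let $N$ be coprime to $D$, and suppose that $X_0^D(N)$ has genus $g\ge2$. For every $\eps>0$, every number field $F$ and every $d\le g$,
\[
\npar_F(X_0^D(N),d)\ll_\eps g^{d/g+\eps}.
\]
\end{theorem}

There are families with $(1/2+o(1))g$ parameters in degree $(1+o(1))g$ (Proposition \ref{prop:fricke}). Theorem \ref{thm:power} therefore determines, unconditionally, the asymptotic degree at which families of dimension proportional to $g$ begin.

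The range of Theorem \ref{thm:bounded} is wide enough to contain the gonality of $X_1(N)$ for all large odd $N$. It thus applies to the first infinite families on these curves, which Derickx--van Hoeij \cite{DvH14} studied in small level.

\begin{theorem}\label{thm:X1}
There is an absolute constant $C$ such that the following hold for every odd $N$.
\begin{enumerate}
\item We have $\npar_F(X_1(N),d)\le C$ for all number fields $F$ and all $d\le\gon_\Q(X_1(N))$.
\item If $J_1(N)$ has no $\Q$-simple factor of positive rank and dimension at most $C$, then $\airr_\Q(X_1(N))=\gon_\Q(X_1(N))$.
\end{enumerate}
\end{theorem}

We do not determine $\airr$ in general, because our method does not exclude abelian varieties of bounded dimension. We also do not claim that the exponent $d/g$ is optimal when $d/g<1$. Our results are independent of the recent progress on Serre's uniformity question described in \cite{Tur26}, which concerns degrees far below those in which infinite families can occur.

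After some background in \S2, the argument has two parts.
\begin{itemize}
\item In \S3 we bound the number of sections of a vector bundle of any rank in terms of its maximal slope. We use a balanced map to a Grassmannian, as in \cite{BLY94,Wang02,AGL07}. The eigenvalue bounds of \cite{BLY94,AGL07} test such a map infinitesimally. We instead compare its values at distant points, in the spirit of Sarnak--Xue \cite{SX91}, and this raises the threshold from $s(1-s)$ to $s$ when $\lambda_1=s(1-s)$. A different way of bounding $\lambda_1$ by holomorphic forms appears in \cite{KMP24}.
\item In \S4 we show, for an arbitrary curve, that such a bound for vector bundles controls the abelian varieties in $W_d$. This step avoids the doubling of the degree in \cite{AH91,Frey94}, and it is the reason for working in all ranks.
\end{itemize}
We combine the two parts in \S5, prove Theorem \ref{thm:X1} in \S6, and give the examples in \S7.

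\section{Some background on congruence curves}

Let $Y=\Gamma\backslash\HH$, and let $m$ be hyperbolic area on $Y$, normalized to have total mass $1$. For $\rho>0$ we write
\[
T(\rho)=\cosh^2(\rho/2),
\]
so that a hyperbolic disc of radius $\rho$ has area $4\pi(T(\rho)-1)$.

\subsection{The spectral gap}
Let $\lambda_1$ be the bottom of the spectrum of the Laplacian on the functions of mean zero in $L^2(Y)$. The next theorem is due to Kim--Sarnak over $\Q$ and to Blomer--Brumley over number fields. It applies to quaternion algebras through the Jacquet--Langlands correspondence.

\begin{theorem}[\cite{KS03,BB11}]\label{thm:gap}
For every congruence curve, $\lambda_1\ge\frac14-\left(\frac7{64}\right)^2=s(1-s)$, where $s=25/64$.
\end{theorem}

Let $A_\rho$ be the operator that averages a function over hyperbolic circles of radius $\rho$. For $0<s<1/2$, put $c_s={}_2F_1(s,s;1;1)$. This series converges, and $c_s>1$. Gauss's formula gives $c_{25/64}<2$.

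\begin{lemma}\label{lem:decay}
Suppose that $\lambda_1\ge s(1-s)$ with $0<s<1/2$. If $f\in L^2(Y)$ has mean zero, then $\|A_\rho f\|\le c_sT(\rho)^{-s}\|f\|$.
\end{lemma}

\begin{proof}
On the part of the spectrum with eigenvalue $\sigma(1-\sigma)$, the operator $A_\rho$ acts by the spherical function (see \cite[Chapter 1]{Iwa02})
\[
\phi_\sigma(\rho)=\frac1{2\pi}\int_0^{2\pi}(\cosh\rho+\sinh\rho\cos\theta)^{-\sigma}\,d\theta
={}_2F_1(\sigma,1-\sigma;1;1-T),
\]
where $T=T(\rho)$. We may take $s\le\operatorname{Re}\sigma\le1/2$. For real $\sigma$, the integral is convex in $\sigma$ and is invariant under $\sigma\mapsto1-\sigma$. Hence $|\phi_\sigma|\le\phi_{\operatorname{Re}\sigma}\le\phi_s$. By Pfaff's transformation,
\[
\phi_s(\rho)=T^{-s}\,{}_2F_1(s,s;1;1-1/T)\le c_sT^{-s}.\qedhere
\]
\end{proof}

\subsection{Embedding numbers and short loops}
In this subsection $X=X_0^D(N)$ with $D>1$. Thus $\Gamma=\cO_N^1/\{\pm1\}$ for an Eichler order $\cO_N$ of level $N$ in the quaternion algebra of discriminant $D$. The genus formula, recalled in \cite[\S2]{PS24}, reads
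\begin{equation}\label{eq:genus}
V=\frac{\varphi(D)\psi(N)}{12},\qquad g=1+V-\frac{e_4}4-\frac{e_3}3 .
\end{equation}
Here $\psi(N)=N\prod_{p\mid N}(1+1/p)$, and $e_4,e_3\le2^{\omega(DN)}$ count the elliptic points of orders $2$ and $3$. In particular $DN\ll V^2$, and $g\sim V$ as $DN\to\infty$.

We use the following consequence of Eichler's theorem and of Ogg's table of local embedding numbers.

\begin{theorem}[{\cite[Theorems 1 and 2]{Ogg83}}]\label{thm:eichler}
Let $S$ be a quadratic order of conductor $f$ and class number $h(S)$. The number of $\cO_N^\times$-classes of optimal embeddings of $S$ in $\cO_N$ is $h(S)\prod_{p\mid DN}\nu_p$, where $\nu_p\le2$ for $p\mid D$ and $\nu_p\le3p^{\operatorname{ord}_p(f)}$ for $p\mid N$.
\end{theorem}

\begin{lemma}\label{lem:loops}
For $R\ge0$, let
\[
n(R)=\int_Y\#\{\gamma\in\Gamma\setminus\{1\}:\dist(x,\gamma x)\le R\}\,dm(x).
\]
Then $n(R)\ll_\eps(Ve^R)^\eps\, e^R/V$.
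\end{lemma}

\begin{proof}
Unfolding the integral gives
\[
4\pi V\,n(R)=\sum_{[\gamma]\ne1}\area\bigl(\Gamma_\gamma\backslash\{x\in\HH:\dist(x,\gamma x)\le R\}\bigr),
\]
where the sum is over conjugacy classes and $\Gamma_\gamma$ is the centralizer. There are no parabolic classes. There are $e_4+2e_3$ elliptic classes, and each contributes $O(e^{R/2})$.

Let $\gamma$ be hyperbolic of trace $t=2\cosh(\ell/2)\ge3$, and let $\ell_0$ be the translation length of a generator of $\Gamma_\gamma$. A point $x$ at distance $r$ from the axis of $\gamma$ satisfies
\[
\sinh(\dist(x,\gamma x)/2)=\cosh r\,\sinh(\ell/2).
\]
So the class contributes only if $t\le B:=2e^{R/2}$, and then it contributes $O(\ell_0B/t)$.

The classes of trace $t$ correspond to $\cO_N^1$-classes of optimal embeddings of the orders $S\supset\Z[\gamma]$. There are $O(t^\eps)$ such orders, and each $\cO_N^\times$-class splits into at most two $\cO_N^1$-classes. If $\eta_S>1$ is the fundamental unit of $S$, then $\ell_0\le4\log\eta_S$. The class number formula gives $h(S)\log\eta_S\ll t^{1+\eps}$. By Theorem \ref{thm:eichler}, the hyperbolic classes contribute in total
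\[
\ll (DNB)^\eps B\sum_f f\cdot\#\{3\le t\le B: f^2\mid t^2-4\},
\]
where $f\le B$ runs over the integers all of whose prime factors divide $N$. The inner count is $O(f^\eps(B/f^2+1))$, so each term of the sum is $O(B^{1+\eps})$. The number of terms is at most $B^\eps\prod_{p\mid N}(1-p^{-\eps})^{-1}\ll(BN)^\eps$. The lemma follows on renaming $\eps$.
\end{proof}

Choose $\rho_0$ with $T(\rho_0)=V+1$, so that a disc of radius $\rho_0$ has the same area as $Y$. Put
\[
b(x,y)=\#\{\gamma\in\Gamma:\dist(x,\gamma y)\le\rho_0\}.
\]
Then $\int_Yb(x,y)\,dm(y)=1$ for every $x$.

\begin{corollary}\label{cor:L2}
We have $\iint b^2\,dm\,dm\ll_\eps V^\eps$.
\end{corollary}

\begin{proof}
Let $B_x$ be the disc of radius $\rho_0$ about $x$. By unfolding,
\[
\iint b^2\,dm\,dm=\frac1{4\pi V}\int_Y\sum_{\gamma\in\Gamma}\area(B_x\cap B_{\gamma x})\,dm(x).
\]
Put $\delta=\dist(x,\gamma x)$. The intersection is empty if $\delta>2\rho_0$. Otherwise it lies in the disc about the midpoint of $x$ and $\gamma x$ whose radius $r$ satisfies $\cosh r\cosh(\delta/2)=\cosh\rho_0$. As $e^{\rho_0}\asymp V$, its area is $O(Ve^{-\delta/2})$. The right side is therefore
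\[
\ll1+\sum_{1\le j\le2\rho_0+1}e^{-j/2}n(j),
\]
which is $O_\eps(V^\eps)$ by Lemma \ref{lem:loops}.
\end{proof}

\section{Sections of vector bundles}

In this section and the next we work over $\C$. For a vector bundle $E\neq0$ on $X$, let $\mu_{\max}(E)$ be the largest slope $\deg E'/\rk E'$ of a nonzero subsheaf $E'\subset E$.

\begin{theorem}\label{thm:bundles}
Let $X$ be a congruence curve, let $w>0$, and let $E$ be a vector bundle on $X$ with $\mu_{\max}(E)\le wV$.
\begin{enumerate}
\item If $\lambda_1\ge s(1-s)$ and $w<s<1/2$, then
\[
\frac{h^0(E)}{\rk E}\le K_s(w):=\frac{s}{s-w}\left(\frac{c_ss}{w}\right)^{w/(s-w)} .
\]
\item If $X=X_0^D(N)$ with $D>1$, then $h^0(E)/\rk E\ll_\eps(V+1)^{w+\eps}$.
\end{enumerate}
\end{theorem}

For example, part (1) and Theorem \ref{thm:gap} show that a line bundle of degree at most $(g-1)/4$ on any congruence curve has at most $21$ independent sections.

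We may assume that $h^0(E)>0$. For a nonzero subspace $U\subset H^0(E)$, let $\rk U$ be the rank of the subsheaf that $U$ generates. Among the subspaces maximizing $\dim U/\rk U$, fix one of least dimension, and put $r=\dim U$ and $n=\rk U$. Then $h^0(E)/\rk E\le r/n$, and
\begin{equation}\label{eq:stable}
\rk U'>\frac nr\dim U'\qquad\text{for all } 0\ne U'\subsetneq U .
\end{equation}
Let $E'$ be the subsheaf generated by $U$. It is a vector bundle of degree at most $nwV$. The dual of its fiber at $x$ is a subspace $\Lambda_x\subset U^\vee$ of dimension $n$. Let $p(x)\in\bigwedge^nU^\vee$ be a Pl\"ucker vector of $\Lambda_x$. The resulting map from $X$ to projective space pulls $\cO(1)$ back to $\det E'$.

The next lemma is a version of the balancing results of \cite{BLY94,Wang02}.

\begin{lemma}\label{lem:balance}
There is a Hermitian inner product on $U^\vee$ for which the orthogonal projections $P_x$ onto $\Lambda_x$ satisfy $\int_YP_x\,dm(x)=\frac nrI$.
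\end{lemma}

\begin{proof}
Start with any inner product, and for $\alpha\in\mathrm{SL}(U^\vee)$ put
\[
\Phi(\alpha)=\int_Y\log\frac{\|\alpha\,p(x)\|}{\|p(x)\|}\,dm(x).
\]
Let $H\ne0$ be Hermitian and traceless, with an orthonormal eigenbasis and eigenvalues $a_1\ge\dots\ge a_r$. Let $U_j\subset U$ be spanned by the first $j$ vectors of the dual basis, and let $J=\{j:\rk U_j>\rk U_{j-1}\}$. The Pl\"ucker coordinate indexed by $J$ is not identically zero. Summation by parts and \eqref{eq:stable} give
\[
\sum_{j\in J}a_j=\sum_{j=1}^{r-1}(a_j-a_{j+1})\left(\rk U_j-\frac{jn}r\right)>0 .
\]
By bounded convergence, $\Phi(e^{\tau H})/\tau$ has a positive limit as $\tau\to\infty$. Moreover $\tau\mapsto\Phi(e^{\tau H})$ is convex and vanishes at $0$. By compactness of the unit sphere, $\Phi(e^H)>0$ for all $H$ of sufficiently large norm. Since $\Phi$ is invariant under left multiplication by unitary matrices, it attains its minimum at some $\alpha_0$.

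Replace the norm by $\|\alpha_0\,\cdot\,\|$. The vanishing of the derivative at the minimum says that $\int\tr(HP_x)\,dm=0$ for all traceless Hermitian $H$. So $\int P_x\,dm$ is a scalar, and its trace is $n$.
\end{proof}

Fix such an inner product, and define
\[
k(x,y)=\frac1n\tr(P_xP_y).
\]
Then $0\le k\le1$ and $\iint k\,dm\,dm=n/r$. We write $\mathbb{E}_\rho$ for the mean over pairs $(x,y)$, where $x$ is distributed according to $m$ and $y$ is uniform on the circle of radius $\rho$ about $x$. The key point is that holomorphy prevents $k$ from decaying quickly, at a rate that does not involve the rank.

\begin{lemma}\label{lem:jensen}
For every $\rho>0$, we have $\mathbb{E}_\rho\log k\ge-w\log T(\rho)$.
\end{lemma}

\begin{proof}
The number $k(x,y)$ is the arithmetic mean of the squared cosines of the principal angles between $\Lambda_x$ and $\Lambda_y$. Their product is
\[
\kappa(x,y)=\frac{|\langle p(y),p(x)\rangle|^2}{\|p(x)\|^2\,\|p(y)\|^2}.
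\]
Hence $\log k\ge\frac1n\log\kappa$.

Choose $p$ to be a nowhere vanishing holomorphic function on $\HH$, and let $\nu=\frac{i}{2\pi}\partial\bar\partial\log\|p\|^2$. This is a positive $\Gamma$-invariant measure, and a fundamental domain $\mathcal F$ has mass $\deg E'$. Fix $x$. The function $y\mapsto\log|\langle p(y),p(x)\rangle|^2$ is subharmonic, so its mean on the circle of radius $\rho$ about $x$ is at least $\log\|p(x)\|^4$. By Jensen's formula, the mean of $\log\|p(y)\|^2$ on this circle is
\[
\log\|p(x)\|^2+\int_\HH G(x,z)\,d\nu(z),\qquad
G(x,z)=\log^+\frac{\tanh^2(\rho/2)}{\tanh^2(\dist(x,z)/2)} .
\]
Thus the mean of $\log\kappa(x,\cdot)$ on the circle is at least $-\int G(x,z)\,d\nu(z)$.

Put $t_0=\tanh^2(\rho/2)$. For fixed $z$, the integral of $G(\cdot,z)$ over $\HH$ with respect to hyperbolic area is
\[
4\pi\int_0^{t_0}\frac{\log(t_0/t)}{(1-t)^2}\,dt=4\pi\int_0^{t_0}\frac{dt}{1-t}=4\pi\log T(\rho).
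\]
The function $G$ is nonnegative and invariant under the diagonal action of $\Gamma$. So its integral over $\mathcal F\times\HH$ equals its integral over $\HH\times\mathcal F$. We obtain
\[
\mathbb{E}_\rho\log\kappa\ge-\frac{\deg E'}{4\pi V}\cdot4\pi\log T(\rho)\ge-nw\log T(\rho).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bundles}]
(1) Write $P_x=\frac nrI+P_x^0$. The matrix $P_x^0$ is traceless, its entries have mean zero, and $\tr((P_x^0)^2)\le n$. We apply Lemma \ref{lem:decay} to each entry. Together with Lemma \ref{lem:jensen} and the concavity of the logarithm, this gives
\[
T^{-w}\le\mathbb{E}_\rho k=\frac nr+\frac1n\,\mathbb{E}_\rho\tr(P_x^0P_y^0)\le\frac nr+c_sT^{-s},
\]
where $T=T(\rho)$ is any number greater than $1$. Taking $T^{s-w}=c_ss/w$ yields $n/r\ge(1-w/s)T^{-w}=1/K_s(w)$.

(2) The probability measure $b\,dm\,dm$ is an average of the measures defining $\mathbb{E}_\rho$ for $\rho\le\rho_0$. Lemma \ref{lem:jensen} and the concavity of the logarithm give
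\begin{align*}
-w\log(V+1)\le\iint b\log k&=\iint b\log\frac kb+\iint b\log b\\
&\le\log\iint k+\log\iint b^2 ,
\end{align*}
where the integrals weighted by $b$ are taken over the set $b>0$. Since $\iint k=n/r$, we get $r/n\le(V+1)^w\iint b^2$. Corollary \ref{cor:L2} completes the proof.
\end{proof}

\section{Abelian varieties of divisors on algebraic curves}

In this section $X$ is any smooth projective complex curve.

\begin{definition}
Let $\mu>0$ and $K\ge1$ be real numbers. We say that $X$ has \textbf{property $P(\mu,K)$} if $h^0(E)\le K\rk E$ for every vector bundle $E$ on $X$ with $\mu_{\max}(E)\le\mu$.
\end{definition}

\begin{theorem}\label{thm:abelian}
Suppose that $X$ has property $P(\mu,K)$ and that $d<\mu$. If $W_d$ contains a translate of an abelian variety of dimension $a$, then
\[
a\le2K\left(\frac{\mu}{\mu-d}\right)^2 .
\]
\end{theorem}

We may assume that $a\ge1$. We begin with an infinitesimal form of the construction of \cite{AH91}. It produces functions with double poles, but their leading coefficients form matrices of rank one.

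\begin{lemma}\label{lem:hessian}
There exist a reduced divisor $Z=\sum_ix_i$ of degree at most $d$, local parameters $z_i\in\C(X)$ at the points $x_i$, linear forms $\ell_i$ spanning the dual of $\C^a$, and a bilinear map $Q\colon\C^a\times\C^a\to H^0(\cO(2Z))$ such that
\[
Q(u,v)=\ell_i(u)\ell_i(v)z_i^{-2}+O(z_i^{-1})\qquad\text{at each }x_i .
\]
\end{lemma}

\begin{proof}
Some component of the inverse image of the translate in $X^d$ dominates it. By generic smoothness, there is a holomorphic section over a small open set, on which we use flat coordinates $t\in\C^a$. After moving the origin, we may assume that any two coordinates of the section that agree at $t=0$ agree identically. We obtain divisors $\sum_im_ix_i(t)$ of degree $d$ in which the points $x_i=x_i(0)$ are distinct. Choose local parameters $z_i$, and put $\zeta_i(t)=z_i(x_i(t))$.

Let $\omega$ be a holomorphic differential on $X$, written as $f_i(z_i)\,dz_i$ near $x_i$. The Abel--Jacobi sum $\sum_im_i\int_0^{\zeta_i(t)}f_i\,dz_i$ is linear in $t$. Differentiating twice at $t=0$ gives
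\[
\sum_im_i\bigl(f_i'(0)\,\partial_u\zeta_i\,\partial_v\zeta_i+f_i(0)\,\partial_u\partial_v\zeta_i\bigr)=0 .
\]
The left side is the sum of the residues of $\omega$ against the principal parts
\[
m_i\bigl(\partial_u\zeta_i\,\partial_v\zeta_i\,z_i^{-2}+\partial_u\partial_v\zeta_i\,z_i^{-1}\bigr).
\]
By Serre duality, some rational function $Q(u,v)$ has these principal parts and no other poles. We require it to vanish at a fixed point outside $Z$. It is then unique, and so it is bilinear in $(u,v)$.

Put $\ell_i(u)=\sqrt{m_i}\,\partial_u\zeta_i$. If every $\ell_i(u)$ vanishes, then the derivative in the direction $u$ of every Abel--Jacobi sum vanishes, and so $u=0$.
\end{proof}

Let $u_1,\dots,u_k\in\C^a$. For a subspace $U\subset\C^a$, let $G_k(U)\subset\cO(2Z)^{\oplus k}$ be the subsheaf generated by the sections
\[
\bigl(Q(u_1,v),\dots,Q(u_k,v)\bigr),\qquad v\in U .
\]
We trivialize the fiber of $\cO(2Z)$ at $x_i$ by $z_i^{-2}$. By Lemma \ref{lem:hessian}, the image of $G_k(U)$ in the fiber $\C^k$ at $x_i$ is
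\begin{equation}\label{eq:line}
\ell_i(U)\cdot\bigl(\ell_i(u_1),\dots,\ell_i(u_k)\bigr).
\end{equation}

Call a vector bundle \textbf{steep} if all of its nonzero quotient bundles have slope greater than $\mu$. The zero bundle is steep. Torsion-free quotients of steep bundles are steep, and so are sums of steep subsheaves of a bundle. Hence there is a largest subspace $U_k\subset\C^a$ for which $G_k(U_k)$ is steep. It does not depend on the order of $u_1,\dots,u_k$. Put
\[
S_k=G_k(U_k),\qquad R=\left\lfloor\frac d{\mu-d}\right\rfloor .
\]

\begin{lemma}\label{lem:steep}
We have $\rk S_k\le R$ and $\dim U_k\ge a-Kk$.
\end{lemma}

\begin{proof}
Let $n=\rk S_k$. By \eqref{eq:line}, the sheaf $S_k\cap\cO(Z)^{\oplus k}$ has colength at most $d$ in $S_k$. Its degree is at most $nd$, because $\cO(Z)^{\oplus k}$ is semistable. Thus $n\mu\le\deg S_k\le(n+1)d$, which gives $n\le R$.

For the second claim, start with $U=\C^a$. If $G_k(U)$ is not steep, let $G'$ be the part of its Harder--Narasimhan filtration with slopes greater than $\mu$. Replace $U$ by the kernel $U'$ of the map $U\to H^0(G_k(U)/G')$. Then $G_k(U')\subset G'$, and property $P(\mu,K)$ gives
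\[
\dim U-\dim U'\le K\bigl(\rk G_k(U)-\rk G_k(U')\bigr).
\]
The rank drops at each step. The process therefore ends at a subspace of $U_k$ whose codimension in $\C^a$ is at most $Kk$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
We take the $u_j$ generic. We will find an index $k$ for which $S_k$ is determined by $u_1,\dots,u_{k-1}$ and a few further parameters, although $S_k$ determines most of the coordinates of $u_k$.

Let $\Omega_0\subset\C$ be a countable algebraically closed field over which $X$ and all the data of Lemma \ref{lem:hessian} are defined. Choose $u_1,u_2,\ldots\in\C^a$ whose coordinates are algebraically independent over $\Omega_0$. Let $\Omega_k$ be the algebraic closure of $\Omega_0(u_1,\dots,u_k)$ in $\C$. The subspace $U_k$ is stable under $\Aut(\C/\Omega_k)$, so it is defined over $\Omega_k$. Note that $\ell_i(u_1)\ne0$ whenever $\ell_i\ne0$.

Suppose first that $S_k=0$ for some $1\le k\le2R+1$. Then \eqref{eq:line} shows that all the $\ell_i$ vanish on $U_k$. So $U_k=0$, and $a\le K(2R+1)$ by Lemma \ref{lem:steep}. As $R+1\le\mu/(\mu-d)$, the theorem holds in this case. From now on we assume that none of these sheaves is zero. In particular $R\ge1$.

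\emph{Step 1: the choice of $k$.}
Let $\pi$ be the projection that forgets the last coordinate. The sheaf $\pi(S_k)=G_{k-1}(U_k)$ is steep. Hence $U_k\subset U_{k-1}$ and $\pi(S_k)\subset S_{k-1}$.

We claim that $\pi$ is injective on $S_k$ when $k>R$. If not, the generic fiber of $S_k$ contains the last standard basis vector of $\C(X)^k$. For $j<k$, choose an element of $\Aut(\C/\Omega_0)$ that exchanges $u_j$ and $u_k$ and fixes the other vectors. It fixes the standard basis, and it carries $S_k$ to the sheaf obtained from $S_k$ by exchanging coordinates $j$ and $k$. So the generic fiber of $S_k$ contains all $k$ standard basis vectors. This contradicts $\rk S_k\le R$.

It follows that $R\ge\rk S_R\ge\rk S_{R+1}\ge\cdots$. We can therefore fix $k$ with $R<k\le2R+1$ and $\rk S_k=\rk S_{k-1}$. Put $S=\pi(S_k)$.

\emph{Step 2: the subsheaf $S$ is defined over an algebraically closed field $\Omega\supset\Omega_{k-1}$ of transcendence degree at most $KkR$ over $\Omega_{k-1}$.}
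Start with $U=U_{k-1}$ and $\Omega=\Omega_{k-1}$. At each stage, $U$ is defined over $\Omega$ and $U_k\subset U\subset U_{k-1}$. Thus $S\subset G_{k-1}(U)$, and these two sheaves have the same rank.

If they are not equal, there are a point $x\in X$ and a nonzero linear form $\xi$ on the fiber of $G_{k-1}(U)$ at $x$ that kills the image of $S$. The pair $(x,[\xi])$ is a complex point of a projective bundle over $X$, which is defined over $\Omega$ and has total dimension $\rk S\le R$. Adjoin the coordinates of this point to $\Omega$, and take the algebraic closure. Then replace $U$ by the kernel of the linear form that $\xi$ induces on it. This kernel is a hyperplane, since $U$ generates the fiber, and it contains $U_k$.

By Lemma \ref{lem:steep}, the process stops after at most $Kk$ steps. At that point $S=G_{k-1}(U)$, which is defined over $\Omega$.

\emph{Step 3: recovering $S_k$.}
The sheaf $S_k$ is the graph of an element of $\Hom(S,\cO(2Z))$. Since $S$ is steep,
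\[
\mu_{\max}(S^\vee(2Z))<2d-\mu<\mu .
\]
Property $P(\mu,K)$ shows that $\Hom(S,\cO(2Z))$ has dimension at most $KR$. This space is defined over $\Omega$. After enlarging $\Omega$ once more, the subsheaf $S_k\subset\cO(2Z)^{\oplus k}$ is defined over $\Omega$, and
\[
\operatorname{trdeg}(\Omega/\Omega_{k-1})\le KkR+KR .
\]

\emph{Step 4: recovering $u_k$.}
Suppose that $\ell_i(U_k)\ne0$. By \eqref{eq:line}, the line spanned by $(\ell_i(u_1),\dots,\ell_i(u_k))$ is defined over $\Omega$. As $\ell_i(u_1)\in\Omega^\times$, we get $\ell_i(u_k)\in\Omega$.

The restrictions of these forms $\ell_i$ span the dual of $U_k$. So at least $a-Kk$ of them are linearly independent, and their values at $u_k$ are algebraically independent over $\Omega_{k-1}$. Hence $a-Kk\le KkR+KR$. Since $k\le2R+1$, we conclude that
\[
a\le K(2R^2+4R+1)\le2K(R+1)^2\le2K\left(\frac\mu{\mu-d}\right)^2.\qedhere
\]
\end{proof}

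\section{Proof of Theorem \ref{thm:bounded} and Theorem \ref{thm:power}}

We first recall the arithmetic input.

\begin{theorem}[\cite{Fal94}]\label{thm:faltings}
Let $W$ be a closed subvariety of an abelian variety over a number field $F$. Then $W(F)$ is a finite union of cosets $y_j+A_j(F)$, where each $A_j$ is an abelian subvariety defined over $F$ and $y_j+A_j\subset W$.
\end{theorem}

\begin{proposition}\label{prop:par}
Let $X$ be a curve over a number field $F\subset\C$. If $X_\C$ has property $P(\mu,K)$ and $d<\mu$, then
\[
\npar_F(X,d)\le3K\left(\frac\mu{\mu-d}\right)^2 .
\]
\end{proposition}

\begin{proof}
Enlarging $F$, we may assume that $X$ has a rational point, and view $W_d$ inside the Jacobian. By Theorems \ref{thm:faltings} and \ref{thm:abelian}, the image of $X^{(d)}(F)$ lies in a closed subset of $W_d$ of dimension at most $2K\mu^2/(\mu-d)^2$. The fibers of $X^{(d)}\to W_d$ are complete linear series of degree $d$, so they have dimension at most $K-1$.
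\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Suppose that $\lambda_1\ge s(1-s)$ with $0<w<s<1/2$, and put $w'=(s+w)/2$. By Theorem \ref{thm:bundles}(1), the curve has property $P(w'V,K_s(w'))$. Proposition \ref{prop:par} gives the result with
\[
C(w)=3K_s(w')\left(\frac{s+w}{s-w}\right)^2 .
\]
Theorem \ref{thm:gap} allows $s=25/64$. If $\lambda_1\ge1/4$ and $w<1/2$, we may take $s=w/2+1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
Put $\mu=d+\eps V$. Since $d/V\le g/(g-1)\le2$, we have $\mu/(\mu-d)\le1+2/\eps$. Theorem \ref{thm:bundles}(2) and Proposition \ref{prop:par} give
\[
\npar_F(X_0^D(N),d)\ll_\eps(V+1)^{d/V+2\eps}.
\]
By \eqref{eq:genus} we have $V+1\ll g$. Also $d/V\le d/g+1/(g-1)$ and $g^{1/(g-1)}\le2$. The theorem follows on renaming $\eps$.
\end{proof}

\section{The first infinite families on $X_1(N)$}

Van Hoeij and Smith used modular units to prove the following bound.

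\begin{theorem}[\cite{vHS21}]\label{thm:vHS}
For $N>8$, the gonality $\gon_\Q(X_1(N))$ is at most the integer nearest to $11N^2/840$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:X1}]
Finitely many levels can be absorbed into $C$, so we take $N$ large. For odd $N$,
\[
V(X_1(N))=\frac{N^2}{24}\prod_{p\mid N}\left(1-\frac1{p^2}\right)\ge\frac{N^2}{24}\cdot\frac8{\pi^2}.
\]
Now
\[
\frac{11}{840}\cdot3\pi^2=0.3877\ldots<0.39<\frac{25}{64}.
\]
So Theorem \ref{thm:vHS} gives $\gon_\Q(X_1(N))\le0.39V$, and part (1) follows from Theorem \ref{thm:bounded}. In the same way, Theorems \ref{thm:bundles}(1) and \ref{thm:abelian} show that for $d\le0.39V$, every abelian variety with a translate in $W_d$ has dimension at most an absolute constant $C$.

For part (2), the fibers of a gonal map show that $\airr_\Q\le\gon_\Q$. Suppose that $d=\airr_\Q(X_1(N))$ is less than the gonality. Then $X_1(N)^{(d)}(\Q)$ is infinite and injects into $W_d(\Q)$. Using a rational cusp, view $W_d$ inside $J_1(N)$. By Theorem \ref{thm:faltings}, it contains a translate of an abelian subvariety $A$ defined over $\Q$ with $A(\Q)$ infinite. Then $\dim A\le C$, and some $\Q$-simple factor of $A$ has positive rank.
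\end{proof}

\section{The thresholds $1/2$ and $1$ cannot be raised}

Theta series show that no uniform bound can hold at half the volume.

\begin{proposition}\label{prop:theta}
Let $M\ge2$ and $X=X_1(4M^2)$. There are a number field $F$ and an integer $d\le V/2$ with $\npar_F(X,d)\ge\lfloor M/2\rfloor$.
\end{proposition}

\begin{proof}
The series $\sum_{n\equiv j\ (\mathrm{mod}\ M)}q^{n^2}$, for $0\le j\le M/2$, are linearly independent. They are modular forms of weight $1/2$ on $\Gamma_1(4M^2)$, all with the theta multiplier \cite{SS77}. By the valence formula, each has $V/2$ zeros, counted with the usual fractional orders at the cusps. Their ratios have rational $q$-expansions. They therefore define, over a number field $F$, a linear series of dimension $\lfloor M/2\rfloor$ and degree $d\le V/2$. This series is a projective space in $X^{(d)}$ whose $F$-points are dense.
\end{proof}

The Fricke involution, which also supplies many of the bielliptic maps in \cite{PS24}, produces large families in degree close to the genus.

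\begin{proposition}\label{prop:fricke}
Let $D>1$ and let $DN\to\infty$. There are an integer $d=(1+o(1))g$ with $d\le g$ and a number field $F$ such that
\[
\npar_F(X_0^D(N),d)\ge(1/2+o(1))g .
\]
\end{proposition}

\begin{proof}
The number $h$ of fixed points of $w_{DN}$ is the class number of $\Z[\sqrt{-DN}]$, plus that of $\Z[(1+\sqrt{-DN})/2]$ when $DN\equiv3\pmod4$ (see \cite[p.~283]{Ogg83}). Hence $0<h\ll_\eps(DN)^{1/2+\eps}$. By \eqref{eq:genus} and the Riemann--Hurwitz formula, the quotient $X^+=X_0^D(N)/\langle w_{DN}\rangle$ has genus
\[
g^+=\frac{2g+2-h}4=(1/2+o(1))g,
\]
and $2g^+\le g$.

Choose $F$ so that $X^+$ has an $F$-point and its Jacobian has a dense set of $F$-points. The variety $(X^+)^{(g^+)}$ is birational to that Jacobian, so its $F$-points are dense as well. Pullback of divisors maps it injectively to $X_0^D(N)^{(d)}$ with $d=2g^+$.
\end{proof}

\begin{thebibliography}{KMP24}

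\bibitem[Abr96]{Abr96} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), no. 20, 1005--1011.

\bibitem[AH91]{AH91} D. Abramovich and J. Harris, \emph{Abelian varieties and curves in $W_d(C)$}, Compositio Math. \textbf{78} (1991), 227--238.

\bibitem[AGL07]{AGL07} C. Arezzo, A. Ghigi, and A. Loi, \emph{Stable bundles and the first eigenvalue of the Laplacian}, J. Geom. Anal. \textbf{17} (2007), 375--386.

\bibitem[Bar99]{Bars99} F. Bars, \emph{Bielliptic modular curves}, J. Number Theory \textbf{76} (1999), 154--165.

\bibitem[BB11]{BB11} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. (2) \textbf{174} (2011), 581--605.

\bibitem[BLY94]{BLY94} J.-P. Bourguignon, P. Li, and S.-T. Yau, \emph{Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. \textbf{69} (1994), 199--207.

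\bibitem[DF93]{DF93} O. Debarre and R. Fahlaoui, \emph{Abelian varieties in $W^r_d(C)$ and points of bounded degree on algebraic curves}, Compositio Math. \textbf{88} (1993), 235--249.

\bibitem[DvH14]{DvH14} M. Derickx and M. van Hoeij, \emph{Gonality of the modular curve $X_1(N)$}, J. Algebra \textbf{417} (2014), 52--71.

\bibitem[Fal94]{Fal94} G. Faltings, \emph{The general case of S. Lang's conjecture}, Barsotti Symposium in Algebraic Geometry, Academic Press, 1994, pp. 175--182.

\bibitem[Fre94]{Frey94} G. Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. \textbf{85} (1994), 79--83.

\bibitem[Iwa02]{Iwa02} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Graduate Studies in Mathematics, vol. 53, Amer. Math. Soc., 2002.

\bibitem[KS03]{KS03} H. Kim and P. Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, Appendix 2 to H. Kim, J. Amer. Math. Soc. \textbf{16} (2003), 139--183.

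\bibitem[KMP24]{KMP24} P. Kravchuk, D. Maz\'a\v{c}, and S. Pal, \emph{Automorphic spectra and the conformal bootstrap}, Commun. Amer. Math. Soc. \textbf{4} (2024), 1--63.

\bibitem[Ogg83]{Ogg83} A. P. Ogg, \emph{Real points on Shimura curves}, Arithmetic and Geometry, Vol. I, Progr. Math., vol. 35, Birkh\"auser, 1983, pp. 277--307.

\bibitem[PS24]{PS24} O. Padurariu and F. Saia, \emph{Bielliptic Shimura curves $X_0^D(N)$ with nontrivial level}, arXiv preprint, January 2024.

\bibitem[Rot02]{Rotger02} V. Rotger, \emph{On the group of automorphisms of Shimura curves and applications}, Compositio Math. \textbf{132} (2002), 229--241.

\bibitem[SX91]{SX91} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem[SS77]{SS77} J.-P. Serre and H. M. Stark, \emph{Modular forms of weight $1/2$}, Modular Functions of One Variable VI, Lecture Notes in Math., vol. 627, Springer, 1977, pp. 27--67.

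\bibitem[Tur26]{Tur26} G. C. Turcas, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015, 2026.

\bibitem[vHS21]{vHS21} M. van Hoeij and H. Smith, \emph{A divisor formula and a bound on the $\Q$-gonality of the modular curve $X_1(N)$}, Res. Number Theory \textbf{7} (2021).

\bibitem[Wan02]{Wang02} X. Wang, \emph{Balance point and stability of vector bundles over a projective manifold}, Math. Res. Lett. \textbf{9} (2002), 393--411.

\end{thebibliography}
\end{document}
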